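\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\H{{\mathcal H}}
\def\L{{\mathcal L}}
\def\SS{{\mathcal S}}
\def\W{{\mathcal W}}

\title[One-sided representations]{One-sided representations of stationary processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stationary process which is a function of the present and past terms of an i.i.d.\ sequence has trivial past tail, and Wiener conjectured the converse. The conjecture is known to fail, because some processes with trivial tail are not functions of an i.i.d.\ sequence in any way. This article addresses the part of Wiener's problem which concerns one-sidedness itself. We prove that his criterion is correct whenever the joint law of the past and the future is not singular with respect to the product of their laws. In fact, adapted couplings of the process with i.i.d.\ noise are then dense among the stationary causal ones. In particular, every absolutely regular process on a countable state space has a one-sided representation. In the opposite direction, we construct a one-dependent real-valued process and a finite-valued finitary factor of fair coin tosses, neither of which has a one-sided representation, although both time reversals do.
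\end{abstract}

\maketitle

\section{Introduction}

A stationary process $X=(X_n)_{n\in\Z}$ with values in a Polish space $\X$ has a \emph{one-sided representation} if
\begin{equation}\label{eq:rep}
X \stackrel{d}{=} \big(f(\xi_n,\xi_{n-1},\xi_{n-2},\ldots)\big)_{n\in\Z}
\end{equation}
for a measurable function $f$ and an i.i.d.\ sequence $\xi$, which can always be taken uniform on $[0,1]$. If $f$ may also read $\xi_{n+1},\xi_{n+2},\ldots$, we speak of a \emph{two-sided representation}. The problem of deciding when \eqref{eq:rep} holds goes back to Wiener \cite{wiener}; see also \cite{rosenblatt59}. Kolmogorov's zero-one law forces the past tail $\bigcap_n\sigma(X_k:k\le n)$ to be trivial, and Wiener's conjecture was that nothing more is needed, as in the linear theory of Wold. Rosenblatt \cite{rosenblatt09} pointed out that this is false. Indeed, the processes of Ornstein \cite{ornstein73} and Kalikow \cite{kalikow} have trivial tails but not even a two-sided representation.

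Two-sided representations are well understood through Ornstein's theory \cite{ornsteinbook}. Two questions about one-sidedness itself remain, and we know of no answer to either in the literature. Does absolute regularity, which yields a two-sided representation \cite{friedmanornstein}, also yield a one-sided one? Does a finite-valued process with a two-sided representation always have a one-sided one? This paper answers both.

Let $\mu$ be the law of $X$, write $\mu_I$ for its marginal on a set $I$ of times, and let
\[
\beta(n)=\tfrac12\big\|\mu_{(-\infty,0]\cup[n,\infty)}-\mu_{(-\infty,0]}\otimes\mu_{[n,\infty)}\big\|,\qquad n\ge1,
\]
where $\|\cdot\|$ is the total variation norm. The process is \emph{absolutely regular} (or $\beta$-mixing, or weak Bernoulli) if $\beta(n)\to0$, and \emph{one-dependent} if $\beta(2)=0$. The condition $\beta(1)<1$ says that the joint law of past and future is not singular with respect to the product of their laws. It holds, for instance, when their mutual information is finite.

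\begin{theorem}[Nonsingular past and future]\label{th:main}
Let $X$ be a stationary process in a Polish space, with $\beta(1)<1$. The following are equivalent:
\begin{enumerate}[(i)]
\item The past tail of $X$ is trivial.
\item $X$ has a one-sided representation.
\item Let $(\xi,X)$ be any stationary coupling of $X$ with an i.i.d.\ uniform sequence which is causal, meaning that $(\xi_k)_{k>n}$ is independent of $(\xi_k,X_k)_{k\le n}$ for each $n$. Then there are processes $X^j_n=f_j(\xi_n,\xi_{n-1},\ldots)$ such that $X^j\stackrel{d}{=}X$ for each $j$ and $(\xi,X^j)$ converges in law to $(\xi,X)$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Absolute regularity]\label{co:beta}
Every absolutely regular stationary process on a countable state space has a one-sided representation. The same holds on a Polish space if, for each $g$, the conditional law of $(X_1,\ldots,X_g)$ given all other coordinates has a density with respect to a fixed $\sigma$-finite measure.
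\end{corollary}

\begin{theorem}[A one-dependent counterexample]\label{th:onedep}
There is a one-dependent stationary process with values in $[0,1]$ which has no one-sided representation, although its time reversal has one.
\end{theorem}

\begin{theorem}[A finite-valued counterexample]\label{th:finite}
There is a finite-valued process $X_n=f(\eta_n,\eta_{n+1},\ldots)$, where $\eta$ is a sequence of fair coin tosses and $f$ a.s.\ reads only finitely many of them, which has no one-sided representation.
\end{theorem}

The counterexamples mark the limits of the positive results. By Theorem \ref{th:onedep}, the hypothesis $\beta(1)<1$ cannot be replaced even by $\beta(2)=0$, and the density assumption in Corollary \ref{co:beta} cannot be dropped. By Theorem \ref{th:finite}, absolute regularity cannot be relaxed to the existence of a two-sided representation, even on a finite state space. We do not obtain a necessary and sufficient condition in the singular case $\beta(1)=1$.

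The proof of Theorem \ref{th:main} is best described in terms of couplings. Let $\Pi^c(\mu)$ be the set of laws of the stationary causal pairs $(\xi,X)$ in (iii). Let $\Pi^c_0(\mu)$ be the subset of \emph{adapted} couplings, under which $X_0$ is a function of $(\xi_n)_{n\le0}$. The first set is compact and contains the independent coupling. Wiener's problem asks whether the second is nonempty, and (iii) says that it is dense in the first.

For processes indexed by a finite set of times, this denseness, with both marginals fixed, is due to Beiglb\"ock and Lacker \cite[Theorem 1.1]{BL}, and our central idea comes from their proof. A nonatomic noise can spare, at almost no cost, the randomness needed to simulate any causal coupling, and a small reserve of this randomness suffices to make the law of the output exactly right. On $\Z$ there is no first time at which to start the simulation. We restart it at sparse random times, and we show that after each restart it forgets its past with high probability. This produces almost adapted couplings, and Baire's theorem turns their denseness into the existence of adapted ones.

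\subsection{Markov chains and chains with infinite memory}
Rosenblatt \cite{rosenblatt60} confirmed Wiener's criterion for countable Markov chains, and Hanson \cite{hanson} treated general chains under a minorization condition. Representations of non-Markovian processes were built by regeneration in \cite{berbee87,CFF} and by coupling innovations in \cite{BMMS,ceillier,ceillierleuridan}. These works impose quantitative conditions on how the law of $X_1$ given the past depends on remote coordinates. Theorem \ref{th:main} needs no such continuity and no mixing rate. In exchange, our noise may carry information about the future of $X$, and we do not claim that it can be recovered from $X$.

\subsection{Ergodic theory and filtrations}
In dynamical terms, \eqref{eq:rep} says that the shift on the past of $X$ is a factor of a one-sided Bernoulli shift. Corollary \ref{co:beta} is thus a one-sided counterpart of the theorem of Friedman and Ornstein \cite{friedmanornstein}. Theorem \ref{th:finite} shows that Ornstein's characterization of the finite-valued factors of Bernoulli shifts does not extend to one-sided codes. One-sided codings in the other direction, onto an i.i.d.\ process, are studied in \cite{ornsteinweiss}, and one-sided isomorphism in \cite{hoffmanrudolph}. Vershik's non-standard filtrations (see \cite{emeryschachermayer}) obstruct those representations in which the filtration of $X$ is immersed in that of the noise. Our counterexamples must exclude all the others as well. The use of Baire's theorem to construct factor maps follows Burton and Rothstein; see \cite{BKS}.

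\subsection{Time series and finite dependence}
Two common frameworks for dependent data are mixing conditions \cite{bradley} and the physical dependence measures of Wu \cite{wu}, which presuppose \eqref{eq:rep}. Corollary \ref{co:beta} shows that absolutely regular series with conditional densities admit the representation required by the second framework. Theorem \ref{th:onedep} shows that no decay rate of the usual mixing coefficients can guarantee it in general. It was known that a one-dependent process need not be a function of \emph{finitely} many consecutive i.i.d.\ variables \cite{AGKV,BGM}, and that on a countable state space it is always a two-sided finitary factor \cite{spinka}.

\subsection{Causal optimal transport}
Denseness theorems which succeeded \cite{BL}, such as \cite{BPS,contlim}, concern a time axis with a starting point. Theorem \ref{th:main} supplies a stationary version. When its conditions hold, the Monge and Kantorovich values agree:
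\[
\inf_{P\in\Pi^c_0(\mu)}\int\Psi\,dP=\min_{P\in\Pi^c(\mu)}\int\Psi\,dP
\]
for every bounded continuous cost $\Psi$. In our two counterexamples the Monge problem is not even feasible.

\subsection{Organization of the paper}
Section \ref{se:tools} collects the tools which do not involve stationarity. Section \ref{se:positive} proves Theorem \ref{th:main} and Corollary \ref{co:beta}. Section \ref{se:negative}, which can be read independently, proves Theorems \ref{th:onedep} and \ref{th:finite}.

\subsection*{Notation}
Intervals of time are intervals of integers. We write $x_I=(x_n)_{n\in I}$ and abbreviate $x_{\le n}$, $x_{>n}$, $\mu_{\le n}$, $\mu_{>n}$ in the obvious way. The space $\X$ carries a complete metric $d\le1$. Sequence spaces carry the product topology, and sets of probability measures the weak topology. For a measure $\nu$ and a probability kernel $K$, we write $\nu\otimes K$ for the measure $\nu(dx)K(x;dy)$. Unless a finite set is specified, ``uniform'' means uniform on $[0,1]$.

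\section{The non-stationary case}\label{se:tools}

\subsection{Weak convergence and spare randomness}
We use two standard facts without further comment. A uniform variable can be split into countably many independent ones. Moreover, for each kernel $K$ into a Polish space there is a measurable $k$ such that $k(x,U)\sim K(x;\cdot)$ when $U$ is uniform; we call this \emph{drawing from $K$ using $U$}. We also need the following.

\begin{lemma}[Lemma 2.1 of \cite{BL}]\label{le:stable}
Let $P_j\to P$ weakly on a product $\Y\times\Y'$ of Polish spaces, and suppose that all of these measures have the same first marginal. If $\varphi:\Y\times\Y'\to\mathbb R$ is bounded, measurable in the first variable, and continuous in the second, then $\int\varphi\,dP_j\to\int\varphi\,dP$.
\end{lemma}

The next lemma is a simple case of \cite[Lemma 4.1]{BL}.

\begin{lemma}\label{le:split}
Let $\xi$ be uniform and $\epsilon>0$. There are independent uniform variables $Y,V,T$, each a function of $\xi$, with $|Y-\xi|\le\epsilon$.
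\end{lemma}
\begin{proof}
Choose $l$ with $2^{-l}\le\epsilon$. Give the first $l$ binary digits of $\xi$ to $Y$, and deal the remaining digits to $Y$, $V$, and $T$ in turn.
\end{proof}

\subsection{Repairing a marginal}
A small error in the law of a process can be corrected without looking ahead. As in \cite[Section 4.3]{BL}, we set aside a small amount of mass at the outset for this purpose.

\begin{lemma}\label{le:repair}
Let $\gamma$ and $\nu$ be probability measures on a product $\prod_{n\ge0}\X_n$ of Polish spaces, with the same marginal on $\X_0$. Suppose $\|\gamma-\nu\|\le2\epsilon^2$, where $0<\epsilon<1$. Let $Y\sim\nu$, and let $U$ be an independent uniform variable. There is a process $Z\sim\gamma$ such that $Z_0=Y_0$, each $Z_n$ is a function of $(Y_{\le n},U)$, and $\PP(Z\ne Y)\le2\epsilon$.
\end{lemma}
\begin{proof}
For $n\ge1$, the Hahn decomposition gives a set $H_n\subset\X_0\times\cdots\times\X_n$ such that $\gamma_{\le n}\le(1-\epsilon)\nu_{\le n}$ on $H_n$ and the reverse inequality holds off $H_n$. Let $\tau(y)=\inf\{n\ge1:y_{\le n}\in H_n\}$. Summing over the values of $\tau$ gives $\gamma(\tau<\infty)\le(1-\epsilon)\nu(\tau<\infty)$. Thus
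\[
\epsilon\,\nu(\tau<\infty)\le\nu(\tau<\infty)-\gamma(\tau<\infty)\le\epsilon^2 .
\]
The measures
\[
R_n=\gamma_{\le n}-(1-\epsilon)1_{\{\tau>n\}}\nu_{\le n},\qquad n\ge0,
\]
are nonnegative. For $n\ge1$, disintegrate $R_n=(R_n)_{\le n-1}\otimes K_n$.

Split $U$ into independent uniforms $U_0,U_1,\ldots$, and define the decreasing events $F_n=\{U_0>\epsilon,\ \tau(Y)>n\}$. Set $Z_0=Y_0$. For $n\ge1$, set $Z_n=Y_n$ on $F_n$, and on $F_n^c$ draw $Z_n$ from $K_n(Z_{\le n-1};\cdot)$ using $U_n$.

We show by induction that $Z_{\le n}\sim\gamma_{\le n}$, the case $n=0$ being clear. On $F_n$ we have $Z_{\le n}=Y_{\le n}$, and so $\PP(Z_{\le n}\in\cdot\,,F_n)=\gamma_{\le n}-R_n$. Subtracting the marginal of this measure from $\gamma_{\le n-1}$, the induction hypothesis gives $\PP(Z_{\le n-1}\in\cdot\,,F_n^c)=(R_n)_{\le n-1}$. Since $U_n$ is independent of $(Z_{\le n-1},1_{F_n})$, it follows that $\PP(Z_{\le n}\in\cdot\,,F_n^c)=R_n$. This completes the induction. Finally, $\PP(Z\ne Y)\le\PP(U_0\le\epsilon)+\nu(\tau<\infty)\le2\epsilon$.
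\end{proof}

\section{Nonsingular past and future}\label{se:positive}

This section proves Theorem \ref{th:main}. The implication (ii) $\Rightarrow$ (i) is Kolmogorov's zero-one law, and (iii) $\Rightarrow$ (ii) follows by starting from the independent coupling. Until the end of Step 4 we assume that $\beta(1)<1$ and that the past tail is trivial, and we prove (iii) in four steps:
\begin{enumerate}
\item We approximate $\mu$ by a law under which past and future interact only through a finite window.
\item We simulate a given causal coupling from a prescribed past, in such a way that the past is soon forgotten with high probability.
\item We restart this simulation at random times to obtain a stationary, almost adapted coupling.
\item We apply Baire's theorem.
\end{enumerate}

\subsection{Step 1: A finite window between past and future}

\begin{lemma}\label{le:window}
For each $\epsilon>0$ there are integers $1\le g<m$ and a probability kernel $Q$ such that the measure
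\[
\tilde\mu(dx)=\mu_{\le0}(dx_{\le0})\,\mu_{>g}(dx_{>g})\,Q\big(x_{\le0},x_{(g,m]};dx_{[1,g]}\big)
\]
satisfies $\|\mu-\tilde\mu\|\le\epsilon$.
\end{lemma}
\begin{proof}
Let $\delta=\epsilon/15$ and $\mu^i=\mu_{\le i}\otimes\mu_{>i}$. Since $\beta(1)<1$, there is a set of positive $\mu$-measure on which $\mu\ll\mu^0$. On the corresponding shift of this set we have $\mu\ll\mu^i$. A trivial tail implies ergodicity, so finitely many such shifts, with $i\ge1$, cover all but $\delta$ of the mass. We thus obtain disjoint sets $B_1,\ldots,B_L$ and densities $\rho_i$ with
\begin{equation}\label{eq:cuts}
1_{B_i}\mu=\rho_i\mu^i,\qquad \mu(B_1\cup\cdots\cup B_L)\ge1-\delta .
\end{equation}

We first bound $\beta(n)$ for large $n$; this part recovers a zero-one law of Berbee \cite{berbee79}. Let $\nu=\sum_i\rho_i\mu^i$, so that $\nu\le\mu$ and $\|\mu-\nu\|\le\delta$. The marginal of $\nu$ on $(-\infty,0]\cup(L,\infty)$ has a density $r(p,x)$ with respect to $\mu_{\le0}\otimes\mu_{>L}$. The function $\bar r(x)=\int r(p,x)\,\mu_{\le0}(dp)$ is a.e.\ at most $1$ and has integral at least $1-\delta$. For a.e.\ $x$, tail triviality and reverse martingale convergence give
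\[
\E[r(X_{\le0},x)\,|\,X_{\le-n}]\to\bar r(x)\quad\text{in }L^1,
\]
and the $L^1$ distance is bounded by $2\bar r(x)$. Hence the marginal of $\nu$ on $(-\infty,-n]\cup(L,\infty)$ is within $\delta+o(1)$ of $\mu_{\le-n}\otimes\mu_{>L}$. It follows that $\limsup_n2\beta(n)\le2\delta$, and we fix $g\ge1$ with
\begin{equation}\label{eq:gap}
2\beta(g+1)\le3\delta .
\end{equation}

Next we show that $\mu$ is almost Markov across a long window. Choose a finite interval $J=[a,b]\supset[1,L+1]$, together with disjoint sets $D_i$ and functions $\phi_i\ge0$ depending only on $x_J$, such that
\[
\mu(D_i\triangle B_i)\le\delta/L,\qquad \|\phi_i-\rho_i\|_{L^1(\mu^i)}\le\delta/L .
\]
By \eqref{eq:cuts}, the measure $\nu'=\sum_i1_{D_i}\phi_i\mu^i$ satisfies $\|\mu-\nu'\|\le3\delta$. Under $\mu^i$, the conditional law of $x_{>b}$ given $x_{\le b}$ depends only on $x_{(i,b]}$, and multiplying by a function of $x_J$ does not change this conditional law. As the $D_i$ are disjoint, we get $\nu'=\nu'_{\le b}\otimes K'$ for a kernel $K'$ depending only on $x_J$. Therefore $\|\mu-\mu_{\le b}\otimes K'\|\le6\delta$.

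Let $K$ be the conditional law of $x_{>b}$ given $x_J$ under $\mu$. Projecting the last inequality onto $[a,\infty)$ gives $\|\mu_J\otimes K-\mu_J\otimes K'\|\le6\delta$. Since both kernels depend only on $x_J$, we conclude that
\begin{equation}\label{eq:markov}
\|\mu-\mu_{\le b}\otimes K\|\le12\delta .
\end{equation}
By stationarity, \eqref{eq:markov} remains true after translating $J$ to the form $(g,m]$, so that $b=m$.

Let $Q$ be the conditional law of $x_{[1,g]}$ given $(x_{\le0},x_{(g,m]})$ under $\mu$. Applying the kernels $Q$ and $K$ to $\mu_{(-\infty,0]\cup(g,m]}$ produces $\mu_{\le m}\otimes K$. Applying them to $\mu_{\le0}\otimes\mu_{(g,m]}$ produces $\tilde\mu$. By \eqref{eq:gap} these two results are within $3\delta$ of each other, and \eqref{eq:markov} finishes the proof.
\end{proof}

\subsection{Step 2: Simulation from a prescribed past}

\begin{proposition}\label{pr:simulate}
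Let $P\in\Pi^c(\mu)$ and $0<\epsilon<1$. Let $W\sim\mu_{\le0}$ and the uniform variables $V,Y_1,Y_2,\ldots$ be independent. There are an integer $m$ and processes of the form
\[
Z_n=\Phi_n(W,V,Y_1,\ldots,Y_n),\qquad \hat Z_n=\Psi_n(V,Y_1,\ldots,Y_n),\qquad n\ge1,
\]
with the following properties:
\begin{enumerate}[(a)]
\item The concatenation $(W,Z_1,Z_2,\ldots)$ has law $\mu$.
\item $(Y_n,\hat Z_n)_{n>m}$ has the same law as $(\xi_n,X_n)_{n>m}$ under $P$.
\item $\PP(Z_n=\hat Z_n\text{ for all }n>m)\ge1-\epsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $g,m,Q,\tilde\mu$ from Lemma \ref{le:window}, with $\|\mu-\tilde\mu\|\le\epsilon^2/2$. Split $V$ into independent uniforms $V',V'',V_0,V_1,\ldots$.

We construct $\hat Z$ as in the transfer principle of \cite[Section 7.1]{BL}, except that its first $m$ terms are drawn at once. Draw $\hat Z_{[1,m]}$ from $\mu_{[1,m]}$ using $V_0$. For $n>m$, use $V_n$ to draw $\hat Z_n$ from the $P$-conditional law of $X_n$ given $(X_{[1,n)},\xi_{(m,n]})$, evaluated at $(\hat Z_{[1,n)},Y_{(m,n]})$. By causality, $\xi_n$ is independent of $(X_{[1,n)},\xi_{(m,n)})$ under $P$. Induction then shows that $(\hat Z_{[1,n]},Y_{(m,n]})$ has the $P$-law of $(X_{[1,n]},\xi_{(m,n]})$. This gives (b), and also $(\hat Z_n)_{n\ge1}\sim\mu_{>0}$.

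Next, draw $\tilde Z_{[1,g]}$ from $Q(W,\hat Z_{(g,m]};\cdot)$ using $V'$, and put $\tilde Z_n=\hat Z_n$ for $n>g$. Then $(W,\tilde Z)\sim\tilde\mu$. Because $\hat Z_{(g,m]}$ depends only on $V_0$, each $\tilde Z_n$ is a function of $(W,V,Y_{[1,n]})$.

Finally, apply Lemma \ref{le:repair} to $(W,\tilde Z)$, with target law $\mu$, parameter $\epsilon/2$, and $U=V''$. Here the whole past $W$ is the zeroth coordinate. The resulting process $Z$ has the required form and satisfies (a) and (c).
\end{proof}

\subsection{Step 3: Restarting at random times}

We measure the failure of a coupling $P\in\Pi^c(\mu)$ to be adapted by
\[
\Delta(P)=\inf_F\E^P\big[d(X_0,F(\xi_{\le0}))\big],
\]
where $F$ ranges over measurable $\X$-valued functions.

\begin{proposition}\label{pr:restart}
Let $P\in\Pi^c(\mu)$, $0<\epsilon<1$, and $r\ge1$. There is $P'\in\Pi^c(\mu)$ with $\Delta(P')\le3\epsilon$ and
\[
|\E^{P'}[\varphi]-\E^P[\varphi]|\le4\epsilon
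\]
for every continuous $[0,1]$-valued function $\varphi$ of $(\xi_n,X_n)_{-r<n\le0}$ which is $1$-Lipschitz in $\xi$ for the maximum norm.
\end{proposition}
\begin{proof}
Take $m,\Phi_n,\Psi_n$ from Proposition \ref{pr:simulate}, and set $\delta=\epsilon/(r+m)$. Let $(\xi_n)_{n\in\Z}$ be i.i.d.\ uniform, and let $(Y_n,V_n,T_n)$ be obtained from $\xi_n$ by Lemma \ref{le:split}. Define the last restart before time $n$ by
\[
\sigma(n)=\max\{s<n:T_s\le\delta\},
\]
and set
\[
\hat X_n=\Psi_{n-s}(V_{s+1},Y_{s+1},\ldots,Y_n),\qquad s=\sigma(n).
\]
Then $\hat X_n=F(\xi_{\le n})$ for a single measurable function $F$ of the shifted sequence. Let $X_{\le0}\sim\mu_{\le0}$ be independent of $\xi$, and for $n\ge1$ define recursively
\[
X_n=\Phi_{n-s}(X_{\le s},V_{s+1},Y_{s+1},\ldots,Y_n),\qquad s=\sigma(n)\vee0 .
\]

Condition on the sequence $T$, so that the restart times become deterministic. At each of them, $X_{\le s}$ is independent of $(V_{s+1},Y_{>s})$. Property (a), stationarity of $\mu$, and induction over the restart times show that $X\sim\mu$ conditionally on $T$. Unconditionally, $\xi_{>n}$ is independent of $(\xi_{\le n},X_{\le n})$ for each $n\ge0$, because $X_{\le n}$ is a function of $(X_{\le0},\xi_{\le n})$.

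The event $A_n=\{0\le\sigma(n)\le n-r-m\}$ is determined by $T$, and
\[
\PP(A_n^c)\le(r+m)\delta+(1-\delta)^n\le2\epsilon
\]
for large $n$. On $A_n$, all times $j\in(n-r,n]$ have the same last restart $s\ge0$, and $j-s>m$. Hence the following hold on $A_n$, conditionally on $T$. By (b), the vector $(Y_j,\hat X_j)_{n-r<j\le n}$ has the law of $r$ consecutive coordinates under $P$. By (c), we have $X_j=\hat X_j$ for all these $j$ with probability at least $1-\epsilon$.

Let $P_n$ be the law of $(\xi_{n+k},X_{n+k})_{k\in\Z}$. Recalling that $|Y_j-\xi_j|\le\epsilon$, we obtain for large $n$
\begin{equation}\label{eq:bounds}
\E^{P_n}\big[d(X_0,F(\xi_{\le0}))\big]\le3\epsilon,\qquad |\E^{P_n}[\varphi]-\E^P[\varphi]|\le4\epsilon .
\end{equation}
All $P_n$ have the same two marginals, so the averages $\frac1N\sum_{n=1}^NP_n$ have a limit point $P'$, which is shift-invariant. Under each $P_n$, the sequence $\xi_{>0}$ has a fixed law and is independent of $(\xi_{\le0},X_{\le0})$. This property survives averaging and weak limits, so $P'\in\Pi^c(\mu)$. Both bounds in \eqref{eq:bounds} pass to $P'$, the first by Lemma \ref{le:stable}.
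\end{proof}

\subsection{Step 4: From almost adapted to adapted}

\begin{proof}[Proof of Theorem \ref{th:main}]
The set $\Pi^c(\mu)$ is nonempty, closed, and tight, and hence a compact metrizable space. By Lemma \ref{le:stable}, $\Delta$ is an infimum of continuous functions on it. The sets $O_j=\{\Delta<1/j\}$ are therefore open. By stationarity, the test functions in Proposition \ref{pr:restart} determine the topology of $\Pi^c(\mu)$ as $r$ varies, so each $O_j$ is dense. By Baire's theorem, $\{\Delta=0\}$ is dense.

If $\Delta(P)=0$, then $X_0$ is a limit in $P$-probability of functions of $\xi_{\le0}$, and so it is a.s.\ such a function itself. By stationarity the same function produces every $X_n$. Thus $\Pi^c_0(\mu)=\{\Delta=0\}$ is a dense $G_\delta$ subset of $\Pi^c(\mu)$, which proves (iii).
\end{proof}

\begin{remark}
The hypotheses were used only through Lemma \ref{le:window}. For an absolutely regular Markov chain on any Polish space, that lemma holds with $m=g+1$. Conclusion (iii) is therefore valid for these chains as well.
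\end{remark}

\subsection{Absolutely regular processes}

\begin{proof}[Proof of Corollary \ref{co:beta}]
The countable case follows from the general one by using counting measure. Under absolute regularity, an event in the past tail is independent of $X_{\ge n}$ for every $n$, and thus of itself. By Theorem \ref{th:main}, it remains to show that $\beta(1)<1$.

Choose $g\ge1$ with $\beta(g+1)<1$. Write a path as $(p,a,x)$, where the three parts are its restrictions to $(-\infty,0]$, $[1,g]$, and $(g,\infty)$. Let $\mu_{\mathrm{out}}$ be the law of $(p,x)$. By assumption,
\[
\mu=\mu_{\mathrm{out}}(dp,dx)\,\kappa(p,a,x)\,\lambda(da)
\]
for a $\sigma$-finite measure $\lambda$. Averaging $\kappa$ over the conditional law of $p$ given $x$ yields the conditional density $\bar\kappa(a,x)$ of $a$ given $x$. Then $\mu(\bar\kappa>0)=1$, and
\[
\mu_{\le0}\otimes\mu_{>0}=\mu_{\le0}(dp)\,\mu_{>g}(dx)\,\bar\kappa(a,x)\,\lambda(da).
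\]
Since $\beta(g+1)<1$, there is a set $B$ with $\mu_{\mathrm{out}}(B)>0$ on which $\mu_{\mathrm{out}}\ll\mu_{\le0}\otimes\mu_{>g}$. The restriction of $\mu$ to $\{(p,x)\in B,\ \bar\kappa>0\}$ is nonzero and absolutely continuous with respect to $\mu_{\le0}\otimes\mu_{>0}$. Hence $\beta(1)<1$.
\end{proof}

\section{Singular past and future}\label{se:negative}

The two counterexamples share a mechanism. The process contains i.i.d.\ data, and it announces in advance a hash of some old data together with some data still to come. A one-sided representation cannot know the coming data far ahead, so it must fit them to the announcement. Any dependence of the old data on remote noise is then passed on to the new data. We arrange such announcements on infinitely many scales, so that this dependence travels from arbitrarily remote times to a fixed window near the origin.

\subsection{Necessary conditions}\label{se:necessary}

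Suppose that $X_n=f(\xi_n,\xi_{n-1},\ldots)$. We compare two runs with different remote noise, a device familiar from \cite{emeryschachermayer,wu}. For $t\ge0$, let $\xi'$ agree with $\xi$ on $(-t,\infty)$ and be an independent copy on $(-\infty,-t]$. A prime marks an object computed from $\xi'$ in place of $\xi$. The following facts will be used:
\begin{enumerate}[(F1)]
\item Given $\H=\sigma(\xi_{>-t})$, the sequences $\xi$ and $\xi'$ are conditionally i.i.d.
\item $X_{\le-t}$ and $X'_{\le-t}$ are independent. For $n\ge-t$, the sequence $\xi_{>n}$ is independent of $(X_{\le n},X'_{\le n})$.
\item If $V$ is a finite-valued function of $X$, then $\PP(V=V')\to1$ as $t\to\infty$.
\end{enumerate}
The first two are immediate. The third follows by approximating $V$ with a function of finitely many $\xi_n$.

The next lemma makes precise that long blocks cannot be foreseen. This is the only place where stationarity of the representation is used.

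\begin{lemma}\label{le:lookahead}
Let $\eta_n=e(\xi_n,\xi_{n-1},\ldots)$ take the values $0$ and $1$ with equal probability. There are $c>0$ and events $G_K\in\sigma(\xi)$ with $\PP(G_K)\to1$ as $K\to\infty$, such that the following holds for all large $K$. If $M\ge K$, if $n\in[-3M,-M]$, and if $\B\subset\{0,1\}^M$ is a random set which has at most $N$ elements and is independent of $\xi_{>n}$, then
\[
\PP\big(\eta_{(n,n+M]}\in\B,\ G_K\big)\le Ne^{-cM}.
\]
\end{lemma}
\begin{proof}
Choose $m$ and a $\{0,1\}$-valued process $\hat\eta_j=\hat e(\xi_{(j-m,j]})$ with $\PP(\hat\eta_0\ne\eta_0)\le1/50$. Let $G_K$ be the event that, for every $M\ge K$, the sequences $\eta$ and $\hat\eta$ differ at no more than $M/10$ sites of $(-3M,0]$. The ergodic theorem gives $\PP(G_K)\to1$.

Let $K\ge3m$. For $s\in\{0,1\}^M$, define
\[
D_s=\#\{j\in(n+m,n+M]:\hat\eta_j\ne s_{j-n}\}.
\]
This is a function of the $M$ variables $\xi_{(n,n+M]}$, and changing one of them changes it by at most $m$. Its mean is at least $0.48(M-m)\ge0.3M$. McDiarmid's inequality \cite{mcdiarmid} gives $\PP(D_s\le M/10)\le e^{-cM}$ with $c=2/(25m^2)$. On the event in the statement, $D_s\le M/10$ for some $s\in\B$. Condition on $\B$ and take a union bound.
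\end{proof}

\subsection{A one-dependent process}

The construction uses polynomial hashing (cf.\ \cite{carterwegman}). Additive secret sharing then hides the long-range relations as soon as a single site is deleted.

For $k\ge1$, let $M_k=2^k$, and let $\K_k$ be the field with $2^{M_k}$ elements. Fix bijections identifying $\{0,1\}^{M_k}$ with $\K_k$ and $\K_{k+1}^2$ with $\K_k^4$. To $v\in\K_{k+1}^2$, identified with $(v_1,\ldots,v_4)$, associate the polynomial
\[
p_v(s)=v_1s+v_2s^2+v_3s^3+v_4s^4,\qquad s\in\K_k .
\]
To each pair $(k,n)$ with $n\in\Z$, attach the adjacent intervals
\[
J^-_{k,n}=(n-2M_k,n],\qquad J^+_{k,n}=(n,n+M_k].
\]
Take the following independent variables, each of which is said to be \emph{located} at the site $j$:
\begin{itemize}
\item fair bits $\eta_j$;
\item uniform elements $U^k_{n,j}$ of $\K_k$, for $j\in J^+_{k,n}$;
\item uniform elements $A^k_{n,j}$ of $\K_k$, for every $j\in J^-_{k,n}$ except the leftmost.
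\end{itemize}
Define
\[
S^k_n=\eta_{(n,n+M_k]}\in\K_k,\qquad U^k_n=\sum_{j\in J^+_{k,n}}U^k_{n,j},\qquad V^k_n=(S^k_n,U^k_n).
\]
Note that $V^{k+1}_{n-2M_k}$ is a function of variables located in $J^-_{k,n}$. We define the missing leftmost variable $A^k_{n,j}$ by the relation
\begin{equation}\label{eq:relation}
A^k_n:=\sum_{j\in J^-_{k,n}}A^k_{n,j}=U^k_n+p_{V^{k+1}_{n-2M_k}}(S^k_n).
\end{equation}
Let $X_j$ list $\eta_j$ and all the $U^k_{n,j}$ and $A^k_{n,j}$, indexed by $k$ and $n-j$. The process $X$ is stationary. Its state space is a countable product of finite sets, which we embed in $[0,1]$. Each $X_j$ is the same function of the independent variables located at $j,j+1,\ldots$, so the time reversal of $X$ has a one-sided representation.

\begin{lemma}\label{le:onedep}
$X_{<0}$ and $X_{>0}$ are independent.
\end{lemma}
\begin{proof}
Given all the $\eta$ and $U$ variables, the vectors $(A^k_{n,j})_j$ are independent, and each is uniform among the vectors with the sum prescribed by \eqref{eq:relation}. Delete the site $0$, and distinguish three types of pairs $(k,n)$.

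If $0\in J^-_{k,n}$, the remaining coordinates of the vector are independent and uniform, whatever their prescribed sum.

If $0\in J^+_{k,n}$, the right side of \eqref{eq:relation} is the deleted variable $U^k_{n,0}$ plus a function of $\eta$ and of the $U$ variables located away from $0$. Different pairs of this type have different deleted variables.

For all other pairs, the right side of \eqref{eq:relation} involves only variables located in $J^-_{k,n}\cup J^+_{k,n}$, an interval which lies on one side of $0$.

Now integrate out the $U$ variables located at $0$. The sums of the second type become independent and uniform, and those of the third type are unaffected. Consequently, the law of $(X_j)_{j\ne0}$ does not change if we replace all the $A^k_{n,j}$ of the first two types by fresh independent uniform variables, located at $j$. After this replacement, $X_{<0}$ and $X_{>0}$ are functions of disjoint families of independent variables.
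\end{proof}

\begin{proof}[Proof of Theorem \ref{th:onedep}]
It remains to exclude a one-sided representation. Suppose there is one, and adopt the notation of Section \ref{se:necessary}. Write $S_k,U_k,V_k,A_k$ for the variables $S^k_n,U^k_n,V^k_n,A^k_n$ at $n=-2M_k$. Then $V_k$ is a function of $X_{(-2M_k,-M_k]}$, while $A_k$ and $V_{k+1}$ are functions of $X_{\le-2M_k}$. Relation \eqref{eq:relation} is a property of the law of $X$, so both runs satisfy
\[
A_k=U_k+p_{V_{k+1}}(S_k).
\]

Let $t=M_j$ and $k<j$. Suppose that $V_k=V'_k$ but $V_{k+1}\ne V'_{k+1}$. Then $S_k$ is a root of
\[
p_{V_{k+1}}(s)-p_{V'_{k+1}}(s)-(A_k-A'_k),
\]
which is a nonzero polynomial of degree at most four. Let $\B$ be its set of roots when $V_{k+1}\ne V'_{k+1}$, and let $\B$ be empty otherwise. By (F2), $\B$ is independent of $\xi_{>-2M_k}$. For large $k_0$ and $G=G_{M_{k_0}}$, Lemma \ref{le:lookahead} therefore gives
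\[
\PP(V_k=V'_k,\ V_{k+1}\ne V'_{k+1},\ G)\le4e^{-cM_k},\qquad k_0\le k<j .
\]
Also by (F2), the uniform variables $V_j$ and $V'_j$ are independent, so $\PP(V_j=V'_j)=4^{-M_j}$. Summing,
\[
\PP(V_{k_0}=V'_{k_0})\le\PP(G^c)+4\sum_{k\ge k_0}e^{-cM_k}+4^{-M_j}.
\]
Fix $k_0$ so large that the right side is below $1/2$ for all $j>k_0$. Letting $j\to\infty$ contradicts (F3).
\end{proof}

\subsection{A finite-valued process}

On a finite state space, an announcement must be much shorter than the block of data it concerns. A single polynomial relation no longer suffices, and we use a form of two-source extractor. Its existence follows by the probabilistic method, as in Chor and Goldreich \cite{chorgoldreich}.

\begin{lemma}\label{le:hash}
Let $\W,\SS,\A$ be finite sets with at least two elements, and let $0<\theta<1$ satisfy $|\A|\ge4e/\theta$. Let $N$ and $\Lambda$ be integers with
\[
N\ge4\theta^{-1}\log_2(|\W||\A|),\qquad \Lambda\ge5\theta^{-1}\log_2|\SS| .
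\]
There is a map $h:\W\times\SS\to\A$ with the following property. If $\pi$ is a measure on $\W\times\A$ of mass at most one, with $\pi(\{w\}\times\A)\le\theta/(2\Lambda)$ for all $w$, then fewer than $N$ points $s\in\SS$ satisfy
\begin{equation}\label{eq:bad}
\pi\{(w,a):h(w,s)=a\}>\theta .
\end{equation}
\end{lemma}
\begin{proof}
Choose the values of $h$ independently and uniformly. For an $N$-element set $S\subset\SS$, call $w$ \emph{$S$-concentrated} if $h(w,\cdot)$ takes some value at least $u=\lceil\theta N/2\rceil$ times on $S$. Since $\binom Nu\le(2e/\theta)^u$, the probability of this is at most
\[
|\A|\binom Nu|\A|^{-u}\le|\A|\,2^{-\theta N/2}\le|\W|^{-1}2^{-\theta N/4}.
\]
These events are independent as $w$ varies. The probability that some $S$ admits at least $\Lambda$ concentrated points is thus at most
\[
|\SS|^N|\W|^\Lambda\big(|\W|^{-1}2^{-\theta N/4}\big)^\Lambda=\big(|\SS|\,2^{-\theta\Lambda/4}\big)^N<1 .
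\]
Fix $h$ for which this does not happen. Suppose \eqref{eq:bad} holds at every point of an $N$-element set $S$, and average its left side over $s\in S$. The $S$-concentrated points contribute at most $\Lambda\cdot\theta/(2\Lambda)$, and the others at most $\theta/2$. This is a contradiction.
\end{proof}

For $k\ge1$, set
\[
r_k=16^k,\qquad M_k=8^{r_k},\qquad R_k=3M_{k+1},\qquad q=2^{10},
\]
so that $M_{k+1}=M_k^{16}$. Let $h_k$ be the map given by Lemma \ref{le:hash} for
\[
\W=\{0,1\}^{R_k},\quad \SS=\{0,1\}^{M_k},\quad \A=\{1,\ldots,q\}^{r_k},\quad \theta=M_k^{-3},\quad N=M_k^{20},\quad \Lambda=5M_k^4 .
\]
The hypotheses hold because $|\A|=2^{r_k}M_k^3$ and $4M_k^3(3M_k^{16}+10r_k)\le M_k^{20}$.

Let $\eta$ be a sequence of fair coin tosses. We write the announcements on its runs of ones. If $\eta_j=0$, set $X_j=0$. If $\eta_j=1$, let $u=\min\{i>j:\eta_i=0\}$. If $r_k<u-j\le2r_k$ for some $k$, which is then unique, let $X_j$ be the letter in position $u-j-r_k$ of the word
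\[
h_k\big(\eta_{(u,u+R_k]},\ \eta_{(u+R_k,u+R_k+M_k]}\big).
\]
Otherwise set $X_j=1$. The process $X$ takes values in $\{0,\ldots,q\}$, and $X_j$ is a function of $(\eta_j,\eta_{j+1},\ldots)$ which a.s.\ reads finitely many terms. Moreover, $\eta_j=1_{\{X_j\ne0\}}$.

For a fixed level $k$ and a time $n$, put $u=n-R_k$ and
\[
w_n=\eta_{(u,n]},\qquad s_n=\eta_{(n,n+M_k]},\qquad a_n=(X_{u-r_k-1},\ldots,X_{u-2r_k}).
\]
Thus $(w_n,a_n)$ is a function of $X_{\le n}$. Call $n$ \emph{$k$-announced} if $\eta_u=0$ and $\eta_{u-1}=\cdots=\eta_{u-2r_k}=1$. In that case $a_n=h_k(w_n,s_n)$.

\begin{proof}[Proof of Theorem \ref{th:finite}]
Suppose $X$ has a one-sided representation, and adopt the notation of Section \ref{se:necessary}. The probability that $(-3M_k,-2M_k]$ contains no $k$-announced time is at most
\[
\big(1-2^{-2r_k-1}\big)^{\lfloor M_k/(2r_k+1)\rfloor},
\]
which is summable in $k$. Let $G$ be the event that $G_{M_{k_0}}$ from Lemma \ref{le:lookahead} occurs and that, for every $k\ge k_0$, this interval contains a $k$-announced time. Fix $k_0$ so large that Lemma \ref{le:lookahead} applies with $K=M_{k_0}$, that $\PP(G)\ge0.9$, and that
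\begin{equation}\label{eq:large}
M_k^{20}e^{-cM_k}\le M_k^{-3}\quad\text{for all }k\ge k_0 .
\end{equation}
Let $t=M_j$ with $j>k_0$, and define
\[
I_k=(-3M_k,-M_k],\qquad c_k=\PP\big(\eta_{I_k}=\eta'_{I_k},\ G,\ G'\big).
\]
We will show by downward induction that
\begin{equation}\label{eq:induction}
c_k\le1/M_k,\qquad k_0\le k\le j .
\end{equation}
This suffices, since (F3) gives $\liminf_{j\to\infty}c_{k_0}\ge0.8$. For $k=j$, fact (F2) gives $c_j\le2^{-2M_j}\le1/M_j$.

Now let $k_0\le k<j$, and write $M=M_k$. On the event defining $c_k$, some $n\in(-3M,-2M]$ is $k$-announced in the primed run. For this $n$ we have $s_n=s'_n$, because $(n,n+M]\subset I_k$. Therefore
\begin{equation}\label{eq:union}
c_k\le\sum_{n\in(-3M,-2M]}\PP\big(a'_n=h_k(w'_n,s_n),\ G,\ G'\big).
\end{equation}
Fix such an $n$, noting that $n>-t$. Let $\pi$ be the conditional law of $(w'_n,a'_n)$ given the entire sequence $\xi$. Since $(w'_n,a'_n)$ is a function of $\xi'_{\le n}$, the measure $\pi$ depends only on $\xi_{(-t,n]}$. With $\theta=M^{-3}$ and $\Lambda=5M^4$, define
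\begin{align*}
\L&=\{w:\text{the first marginal of $\pi$ gives $w$ mass more than }\theta/(2\Lambda)\},\\
\B&=\big\{s:\pi\{(w,a):w\notin\L,\ a=h_k(w,s)\}>\theta\big\}.
\end{align*}
Then $|\L|\le2\Lambda/\theta=10M^7$. Lemma \ref{le:hash}, applied to the restriction of $\pi$ to $(\W\setminus\L)\times\A$, gives $|\B|\le M^{20}$. Both sets are $\H$-measurable and independent of $\xi_{>n}$. We split the event in \eqref{eq:union} into three cases.

First, by conditioning on $\xi$ and using the definition of $\B$,
\[
\PP\big(s_n\notin\B,\ w'_n\notin\L,\ a'_n=h_k(w'_n,s_n)\big)\le M^{-3}.
\]
Second, Lemma \ref{le:lookahead} and \eqref{eq:large} give
\[
\PP(s_n\in\B,\ G)\le M^{-3}.
\]
Third, set $\lambda(w)=\PP(w'_n=w,\ G'\,|\,\H)$. The Cauchy--Schwarz inequality and (F1) yield
\[
\PP(w'_n\in\L,\ G')^2=\Big(\E\sum_{w\in\L}\lambda(w)\Big)^2\le10M^7\,\E\sum_w\lambda(w)^2=10M^7\,\PP(w_n=w'_n,\ G,\ G').
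\]
The interval $(n-R_k,n]$ read by $w_n$ contains $I_{k+1}$. The last probability is thus at most $c_{k+1}$, which is at most $M^{-16}$ by the induction hypothesis. Hence
\[
\PP(w'_n\in\L,\ G')\le(10M^{-9})^{1/2}\le M^{-3}.
\]
The sum in \eqref{eq:union} has $M$ terms, so $c_k\le3M^{-2}\le1/M$. This establishes \eqref{eq:induction} and completes the proof.
\end{proof}

\end{document}
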